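\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcounter{claim}
\renewcommand{\theclaim}{\Alph{claim}}
\newenvironment{claim}{\refstepcounter{claim}\par\medskip\noindent{\it Claim~\theclaim.}\ }{\par\smallskip}
\newenvironment{subproof}{\par\noindent{\sl Proof of Claim~\theclaim.}\ }{$\,\triangleleft$\par\medskip}
\newcounter{oq}
\newcommand{\que}{\refstepcounter{oq}\par\smallskip\noindent{\sc \theoq.}~}

\newcommand{\Ind}{\mathit{Ind}}
\newcommand{\Clique}{\mathit{Clique}}
\newcommand{\Block}{\mathit{Block}}
\newcommand{\calP}{\mathcal P}
\newcommand{\setdef}[2]{\left\{\,#1:\,#2\,\right\}}

\title[Regular Resolution and Ramsey Graphs]{On the Regular Resolution Complexity of\\ Clique in Ramsey Graphs}
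\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R(G,F)$ be the minimum length of a regular resolution proof, in the
standard unary encoding, that an $n$-vertex graph $G$ has no induced copy of a
graph $F$. Atserias, Bonacina, de Rezende, Lauria, Nordstr\"om, and Razborov
proved that $R(G,K_k)=n^{\Omega(\log n)}$ for $k=\lceil2\log n\rceil$ and almost
all $G$. They asked whether this is true for \emph{every} Ramsey graph $G$.
We show that it is. If $G$ has no clique and no independent set of size
$c\log n$, then $R(G,F)=n^{\Omega(\log n)}$ for every $F$ with $O(\log n)$
vertices, which is optimal. A superpolynomial bound remains true when $c\log n$
is replaced by any fixed power of $\log n$, and so it applies to the known
explicit Ramsey graphs. The proof is based on an extension game and uses only
a lower bound on the edge density between large sets.

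We also show that the Ramsey property does not imply hardness for semialgebraic
proofs: some Ramsey graphs have Sherali--Adams proofs of $K_k$-freeness of
polynomial size, with polynomially bounded coefficients.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

For a graph $G$ on $n$ vertices and a pattern graph $F$ on the vertex set
$\{1,\ldots,k\}$, let $\Ind(G,F)$ be the CNF formula with variables $x_{i,v}$,
where $1\le i\le k$ and $v\in V(G)$, and with the clauses
\begin{align*}
&\textstyle\bigvee_{v}x_{i,v} &&\text{for each $i$},\\
&\neg x_{i,u}\vee\neg x_{i,v} &&\text{for each $i$ and $u\ne v$},\\
&\neg x_{i,u}\vee\neg x_{j,v} &&\text{for $i\ne j$, if $u=v$ or if exactly one of $uv$ and $ij$ is an edge}.
\end{align*}
Its satisfying assignments are the induced embeddings of $F$ in $G$. The formula
$\Clique(G,k)=\Ind(G,K_k)$ is the usual \emph{unary encoding} of the $k$-clique
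problem. Let $R(G,F)$ denote the minimum length of a regular resolution
refutation of $\Ind(G,F)$, with $R(G,F)=\infty$ if the formula is satisfiable.
For $F$-free $G$ we have
\begin{equation}\label{eq:trivial}
n\le R(G,F)\le n^{O(k)}.
\end{equation}
The upper bound comes from exhaustive search. The lower bound holds because a
refutation has to use a clause with $n$ literals and to remove them one by one.

Regular resolution can be much faster than exhaustive search. For example, a
$(k-1)$-colorable graph can have $(n/k)^{k-1}$ maximal cliques, and yet
$R(G,K_k)\le2^kn^{O(1)}$ for every such graph \cite{BGL13}. The refutation forgets
the vertices it has examined and remembers only their colors. Atserias et
al.~\cite{ABRLNR21} showed that regular resolution also captures several
state-of-the-art clique algorithms.

We are interested in $R(G,F)$ for Ramsey graphs. Call $G$ \emph{$K$-Ramsey} if all
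its cliques and independent sets have fewer than $K$ vertices. Almost all graphs
are $(2\log n)$-Ramsey, but such graphs are notoriously hard to exhibit. It is
natural to ask if the Ramsey property has a short proof for at least one of them.
We first recall what is known.

\subsection*{Proof complexity of clique formulas.}
For random graphs of suitable density, a lower bound $n^{\Omega(k)}$ was proved by
Beyersdorff, Galesi, and Lauria \cite{BGL13} for tree-like resolution and by
Atserias et al.~\cite{ABRLNR21} for regular resolution. For $G(n,1/2)$ and
$k\ge2\log n$, the latter bound reads
\begin{equation}\label{eq:random}
R(G,K_k)\ge n^{\Omega(\log^2n/k)}.
\end{equation}
Pang \cite{Pang21} extended this work to a system between regular and general
resolution. De Rezende, Potechin, and Risse \cite{RPR23} proved that $G(n,1/2)$
requires size $n^{\Omega(\log n)}$ in Sherali--Adams with polynomially bounded
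coefficients. Recently, Atserias \cite{Atserias26} obtained the bound
$n^{\Omega(k)}$ for general resolution on graphs produced by a reduction from 3-SAT.

For arbitrary $(c\log n)$-Ramsey graphs, Lauria, Pudl\'ak, R\"odl, and Thapen
\cite{LPRT17} proved the bound $n^{\Omega(\log n)}$ for resolution in the
\emph{binary} encoding, where a vertex is specified by $\log n$ bits. A clause of the
unary encoding is far more expressive, as it can confine each of the $k$ vertices
to an arbitrary set. For this encoding the bound has been known only for tree-like
refutations \cite{LPRT17,Lauria18}. Atserias et al.~\cite{ABRLNR21} ask whether
their results hold deterministically for pseudorandom graphs. Specifically, they
ask whether $\Clique(G,\lceil2\log n\rceil)$ requires regular, or even general,
resolution refutations of length $n^{\Omega(\log n)}$ for every $(2\log n)$-Ramsey
graph $G$. Their own argument rests on a delicate property of common neighborhoods
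in random graphs, which is not known to follow from the Ramsey property.

\subsection*{Our results on Ramsey graphs.}
In Section \ref{s:ramsey} we answer this question for regular resolution. We prove
that
$$
R(G,F)\ge n^{\Omega(\log^2n/k)}
$$
for every $(c\log n)$-Ramsey graph $G$ and every pattern $F$ with $k\ge\log n$
vertices, where the implied constant depends only on $c$ (Theorem \ref{thm:main}).
Thus \eqref{eq:random} holds for all Ramsey graphs and all patterns. For
$k=O(\log n)$ this matches the upper bound in \eqref{eq:trivial}. We do not settle
the question for general resolution.

Like \eqref{eq:random}, this bound becomes trivial at $k=\log^2n$. By iterating our
argument we go beyond this point: $R(G,F)$ is superpolynomial whenever $G$ is
$(\log n)^{O(1)}$-Ramsey and $k=(\log n)^{O(1)}$ (Theorem \ref{thm:polylog}). This
covers the explicit Ramsey graphs of Li \cite{Li23}. We also derive the bound
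$n^{\Omega(k)}$ from an eigenvalue condition (Theorem \ref{thm:spectral}). All three
results come from a statement about dense multipartite graphs, which is proved in
Sections \ref{s:game} and \ref{s:lower}.

In Section \ref{s:sa} we show that the lower bound of \cite{RPR23}, in contrast to
\eqref{eq:random}, does not extend from random graphs to Ramsey graphs. For some
constant $c$, there are $(c\log n)$-Ramsey graphs $G$ such that
$\Clique(G,\lceil c\log n\rceil)$ has a Sherali--Adams refutation of polynomial size
with polynomially bounded coefficients.

\subsection*{Comparison to the extension axioms.}
Our use of an extension property resembles the method of Verbitsky and Zhukovskii \cite{VZ19} for bounding
the number of first-order variables needed to express the existence of an induced
$F$. They take an $F$-free host graph satisfying an extension axiom. On such a
graph Duplicator can always place one more pebble, and so the absence of $F$ goes
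unnoticed.

An extension axiom alone cannot force long resolution proofs. Indeed, the random
$(k-1)$-partite graphs of \cite[Section 3]{VZ19} satisfy the $(k-1)$-th extension
axiom and, being $(k-1)$-colorable, have short refutations. We use a robust form of
extension that Ramsey graphs do have, and we let Duplicator pebble different
objects. At each moment, the refutation leaves a set of candidates for the $j$th
vertex of $F$. Duplicator pebbles a logarithmic number of \emph{candidates}, in such a
way that none of the small candidate sets occurring anywhere in the refutation
contains them all. If the refutation is short, she has plenty of room to do this.
By the extension property, she can still do it after a logarithmic number of other
vertices of $F$ have been placed. Her pebbles then certify that the candidate set is
much larger than the common neighborhood of these vertices would suggest, and the
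game can be started afresh.

\section{Preliminaries}\label{s:prel}

The \emph{resolution rule} derives a clause $A\vee B$ from the premises $A\vee x$ and
$B\vee\neg x$; we say that $x$ is \emph{resolved}. A \emph{refutation} of a CNF formula
is a derivation of the empty clause from its clauses. The \emph{length} of a
refutation is the number of clauses in it. A refutation is \emph{regular} if no
variable is resolved twice along any path in its derivation DAG. Substituting
constants for some variables turns a regular refutation into a regular refutation of
the restricted formula, of no greater length; see \cite[Section 2]{ABRLNR21}.

Let $H$ be a $k$-partite graph with parts $V_1,\ldots,V_k$, each of size $N$. The
\emph{block formula} $\Block(H)$ has a variable $x_v$ for each vertex $v$. Its clauses
are the \emph{block clauses} $\bigvee_{v\in V_j}x_v$ and the clauses
$\neg x_u\vee\neg x_v$ for all distinct non-adjacent $u,v$, including those in the same
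part. Let $R(H)$ denote the minimum length of a regular refutation of $\Block(H)$.

Given $G$, $F$, and disjoint sets $V_1,\ldots,V_k\subseteq V(G)$ of equal size, we
define the \emph{compatibility graph} $H$ on these parts. For $i\ne j$, vertices
$u\in V_i$ and $v\in V_j$ are adjacent in $H$ if $uv$ and $ij$ are both edges or both
non-edges. The following observation goes back to \cite{BIS07}.

\begin{lem}\label{lem:block}
$R(G,F)\ge R(H)$ for every compatibility graph $H$ of $G$ and $F$.
\end{lem}

\begin{proof}
Setting $x_{i,v}=0$ for all $v\notin V_i$ turns $\Ind(G,F)$ into $\Block(H)$.
\end{proof}

\subsection*{Further graph-theoretic definitions.}
We write $e(X)$ for the number of edges inside a vertex set $X$, and $e(A,B)$ for the
number of edges between disjoint sets $A$ and $B$. The corresponding \emph{densities}
are $d(X)=2e(X)/|X|^2$ and $d(A,B)=e(A,B)/(|A||B|)$.

Let $1\le\Lambda\le N$ and $0<\delta\le1$. A $k$-partite graph $H$ as above is
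\emph{$(\Lambda,\delta)$-dense} if $d(A,B)\ge\delta$ whenever $A$ and $B$ are subsets of
two different parts and $|A|,|B|\ge N/\Lambda$. We use this through the following
extension property.

\begin{lem}\label{lem:extension}
Let $H$ be $(\Lambda,\delta)$-dense and let $D\subseteq V_j$ have size at least
$N/\Lambda$. Then all but at most $kN/\Lambda$ vertices outside $V_j$ have at least
$\delta|D|$ neighbors in $D$.
\end{lem}

\begin{proof}
Otherwise the exceptional vertices of some part form a set $A$ with $|A|\ge N/\Lambda$
and $d(A,D)<\delta$.
\end{proof}

All logarithms are binary.

\section{Persistent random sets and an extension game}\label{s:game}

This section does not involve graphs or proofs. Let $V$ be a set of size $N$. A
\emph{process} on $V$ is a sequence $Y_0=V,Y_1,Y_2,\ldots$ of random subsets of $V$,
defined on a finite probability space. At each time $t$ there is a \emph{history},
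which determines $Y_t$ and all earlier histories. The sets $Y_t$ need not be nested.
The process \emph{has at most $S$ values} if there is a fixed family of at most $S$
sets to which all $Y_t$ always belong.

Let $T\ge1$ be an integer, $0<\sigma\le1$, and $\theta>0$. We call a process
\emph{$(T,\sigma,\theta)$-persistent} if, for every $t$, every history at time $t$, and
every $D\subseteq Y_t$ with $|D|\ge\theta N$,
$$
\Pr\bigl[\,|D\cap Y_{t+T}|<\sigma|D|\,\bigr]\le\theta,
$$
where the probability is conditioned on this history. Increasing $\theta$ makes the
condition weaker.

\begin{lem}\label{lem:survive}
If a process is $(T,\sigma,\theta)$-persistent and $q\ge1$ is an integer with
$\sigma^{q-1}\ge\theta$, then $\Pr[Y_{qT}=\emptyset]\le q\theta$.
\end{lem}

\begin{proof}
Apply the definition with $D=Y_{iT}$ for $i=0,\ldots,q-1$ in turn. Unless one of these
$q$ applications fails, we have $|Y_{iT}|\ge\sigma^iN$ for all $i\le q$.
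\end{proof}

In general, a persistent process may shrink by a constant factor at every step, as
does the intersection of $t$ random subsets of $V$. Our goal is to show that a process
with few values shrinks much more slowly.

Let $\calP\subseteq V^w$ be a set of $w$-tuples and let $b>0$. Consider the following
\emph{extension game}. In each of $w$ rounds, Spoiler bans fewer than $b$ elements of
$V$ for this round, and Duplicator pebbles an element that is not banned. She wins if
the resulting tuple belongs to $\calP$. Accordingly, we call a tuple of length $w$
\emph{$(\calP,b)$-winning} if it belongs to $\calP$. A shorter tuple $x$ is
\emph{$(\calP,b)$-winning} if its extension $xv$ is $(\calP,b)$-winning for at least $b$
elements $v$. We say that $\calP$ is \emph{$b$-thick} if the empty tuple is
$(\calP,b)$-winning. Every winning tuple extends to a member of $\calP$; in particular,
a thick set is non-empty. Closely related notions are the block sources of Chor and
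Goldreich \cite{CG88} and the thick sets of Raz and McKenzie \cite{RM99}.

\begin{lem}\label{lem:half}
Let $\emptyset\ne D\subseteq V$ and $\calP\subseteq D^w$. If $|\calP|\ge|D|^w/2$, then
$\calP$ is $\frac{|D|}{2w}$-thick.
\end{lem}

\begin{proof}
Let $b=|D|/(2w)$ and assume that the empty tuple is not $(\calP,b)$-winning. Choose a
uniformly random tuple in $D^w$, one entry at a time. It belongs to $\calP$ only if at
some step a non-winning tuple is extended to a winning one. This has probability less
than $wb/|D|=1/2$, a contradiction.
\end{proof}

The next lemma says that Duplicator keeps a winning strategy while the process runs.

\begin{lem}\label{lem:thick}
Consider a $(T,\sigma,\theta)$-persistent process and condition on a history at time
$t$. Let $\calP\subseteq Y_t^w$ be $b$-thick, where $b\ge\theta N$. Then
$\calP\cap Y_{t+T}^w$ is $\frac{\sigma b}4$-thick, except with probability at most
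$2\theta(4/\sigma)^w$.
\end{lem}

\begin{proof}
Write $Y'=Y_{t+T}$, $\calP'=\calP\cap(Y')^w$, and $b'=\sigma b/4$. For a tuple $x$ of
length at most $w$, let $E_x$ be the event that all entries of $x$ lie in $Y'$ and $x$
is not $(\calP',b')$-winning. For the empty tuple this is the event that $\calP'$ is not
$b'$-thick. Assume that its probability exceeds $2\theta(4/\sigma)^w$.

We construct, for $i=0,\ldots,w$, a $(\calP,b)$-winning tuple $x$ of length $i$ with
\begin{equation}\label{eq:Ex}
\Pr[E_x]\ge2\theta(4/\sigma)^{w-i}.
\end{equation}
For $i=0$ take the empty tuple. Suppose that $x$ has been found for some $i<w$. Let $A$
be the set of all $v$ for which $xv$ is $(\calP,b)$-winning. This is a fixed subset of
$Y_t$, and $|A|\ge b\ge\theta N$. By persistence, the events $E_x$ and
$|A\cap Y'|\ge\sigma|A|$ occur together with probability at least
$\Pr[E_x]-\theta\ge\Pr[E_x]/2$. When $E_x$ occurs, fewer than $b'\le\sigma|A|/4$ of the
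tuples $xv$ are $(\calP',b')$-winning. Hence, when both events occur, $E_{xv}$ holds for
at least $\frac34\sigma|A|$ elements $v\in A$. Therefore
$$
\sum_{v\in A}\Pr[E_{xv}]\ge\frac38\,\sigma|A|\Pr[E_x],
$$
and some $v\in A$ has $\Pr[E_{xv}]\ge\frac\sigma4\Pr[E_x]$. The tuple $xv$ satisfies
\eqref{eq:Ex} for $i+1$.

For $i=w$ we obtain a tuple $x\in\calP$ with $\Pr[E_x]>0$. But if all entries of $x$ lie
in $Y'$, then $x\in\calP'$, and so $E_x$ cannot occur.
\end{proof}

\begin{lem}\label{lem:amplify}
Suppose that a $(T,\sigma,\theta)$-persistent process has at most $S$ values. Then, for
every integer $w\ge1$, it is $(wT,\sigma',\theta')$-persistent, where
$$
\sigma'=(2S)^{-1/w}\quad\text{and}\quad\theta'=(4/\sigma)^{2w}\,\theta.
$$
\end{lem}

\begin{proof}
Fix a history at time $t$ and a set $D\subseteq Y_t$ with $|D|\ge\theta'N$. Call a value
$Z$ of the process \emph{small} if $|D\cap Z|<\sigma'|D|$. Let
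$$
\calP_0=D^w\setminus\bigcup_{Z\text{ small}}Z^w.
$$
We have removed at most $S(\sigma'|D|)^w=|D|^w/2$ tuples. By Lemma \ref{lem:half},
$\calP_0$ is $b$-thick for $b=|D|/(2w)$. Since $2w\le(4/\sigma)^w$, we have
$(\sigma/4)^wb\ge\theta N$.

For $i=1,\ldots,w$ let $\calP_i=\calP_{i-1}\cap Y_{t+iT}^w$. This set is determined by
the history at time $t+iT$. If $\calP_{i-1}$ is $(\sigma/4)^{i-1}b$-thick, then by Lemma
\ref{lem:thick} the set $\calP_i$ is $(\sigma/4)^ib$-thick, except with conditional
probability at most $2\theta(4/\sigma)^w$. Hence $\calP_w\ne\emptyset$, except with
probability at most $2w\theta(4/\sigma)^w\le\theta'$.

If $\calP_w\ne\emptyset$, then $Y_{t+wT}$ contains all entries of some tuple in
$\calP_0$. Therefore $Y_{t+wT}$ is not small, that is,
$|D\cap Y_{t+wT}|\ge\sigma'|D|$.
\end{proof}

\begin{rem}
Applying the definition of persistence $w$ times would give the factor $\sigma^w$. The
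factor $\sigma'$ does not depend on $\sigma$ and improves as $w$ grows.
\end{rem}

\section{A lower bound for dense multipartite graphs}\label{s:lower}

In this section, $H$ is a $(\Lambda,\delta)$-dense $k$-partite graph such that
\begin{equation}\label{eq:standing}
k\le\Lambda^{1/20},\qquad\delta\ge\Lambda^{-1/20},\qquad\Lambda\ge\Lambda_0,
\end{equation}
where $\Lambda_0$ is a sufficiently large absolute constant. We obtain a process from a
random walk on a refutation. A walk of this kind, with forced and random answers, is
used in \cite{ABRLNR21} for bottleneck counting. Our analysis of it is different.

\begin{lem}\label{lem:walk}
Suppose that $\Block(H)$ has a regular refutation of length $S$. Then there is a
$(1,\delta/2,\Lambda^{-1/3})$-persistent process with at most $S$ values such that
$$
\Pr[Y_t=\emptyset]\ge1/k\quad\text{for all }t\ge k.
$$
\end{lem}

\begin{proof}
For a clause $C$, let $Q(C)=\setdef{u}{\neg x_u\in C}$. Set $\pi=\Lambda^{1/2}/N$.

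The walk starts at the empty clause. Suppose that it is at a clause $C$ that was
obtained by resolving $x_v$. We say that $v$ is \emph{queried}, and we give $x_v$ a value
as follows. Call $v$ \emph{free} if it is adjacent to all vertices of $Q(C)$ and no
variable of its part has received the value 1 so far. If $v$ is free, we toss a coin and
set $x_v=1$ with probability $\pi$ and $x_v=0$ otherwise. If $v$ is not free, we set
$x_v=0$. The walk then moves to the premise of $C$ that contains the falsified literal of
$x_v$. It ends at a clause of $\Block(H)$.

Note that the new clause is contained in $C$, apart from the literal just falsified.
By regularity, no vertex is queried twice. Thus the values form a partial assignment,
and this assignment falsifies every clause visited.

\begin{claim}\label{cl:end}
The walk ends at the block clause of a part in which no variable has received the
value~1. In particular, the value 1 is given at most $k-1$ times.
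\end{claim}

\begin{subproof}
A vertex enters the set $Q(C)$ only by receiving the value 1, and then it is adjacent to
all vertices already there. Hence $Q(C)$ is always a clique, and the walk cannot end at
a clause $\neg x_u\vee\neg x_v$ of $\Block(H)$. So it ends at a block clause, which is
falsified by the assignment. Each of the other parts receives the value 1 at most once.
\end{subproof}

We cut the walk into \emph{stages}. A stage finishes just after a step that gives the
value 1, or when the walk ends. All stages after the end of the walk are empty. The
history at time $t$ is the walk up to the end of stage $t$. Let $C_t$ be the clause
reached at this moment, $C_0$ being the empty clause.

Fix a part $V_j$. For a clause $C$, define its set of \emph{candidates} by
$$
Z(C)=\setdef{v\in V_j}{\text{the literal $x_v$ is not in $C$, and $v$ is adjacent to all of }Q(C)}.
$$
Let $Y_t=V_j$ if a variable of $V_j$ has received the value 1 in the first $t$ stages,
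and let $Y_t=Z(C_t)$ otherwise. Since $Z(C_0)=V_j$, this is a process on $V_j$ with at
most $S$ values.

\begin{claim}\label{cl:persist}
This process is $(1,\delta/2,\Lambda^{-1/3})$-persistent.
\end{claim}

\begin{subproof}
Fix a history at time $t$ and a set $D\subseteq Y_t$ with $|D|\ge\Lambda^{-1/3}N$.
Consider two bad events in stage $t+1$.

The first is that the value 1 is given to a vertex outside $V_j$ with fewer than
$\delta|D|$ neighbors in $D$. By Lemma \ref{lem:extension}, and because each vertex is
queried at most once, its probability is at most $\pi kN/\Lambda=k\Lambda^{-1/2}$.

The second is that at least $\delta|D|/2$ coin tosses give the value 0. Since the value 1
finishes the stage, its probability is at most
$(1-\pi)^{\delta|D|/2}\le\exp(-\delta\Lambda^{1/6}/2)$. By \eqref{eq:standing}, the sum
of the two probabilities is at most $\Lambda^{-1/3}$.

Suppose that neither event occurs. If a variable of $V_j$ has received the value 1 by
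the end of stage $t+1$, then $D\subseteq V_j=Y_{t+1}$. Otherwise $Y_t=Z(C_t)$ and
$Y_{t+1}=Z(C_{t+1})$. Every query in this stage is made at a clause $C$ with
$Q(C)\subseteq Q(C_t)$. Hence every vertex of $D$ queried in this stage is free and
receives the value 0 by a coin toss. There are fewer than $\delta|D|/2$ such vertices.

Let $v$ be any other vertex of $D$. The literal $x_v$ is not in $C_t$, and so it is not
in $C_{t+1}$. If the value 1 is not given in this stage, then
$Q(C_{t+1})\subseteq Q(C_t)$ and $v\in Y_{t+1}$. If it is given to a vertex $u$, then
$Q(C_{t+1})\subseteq Q(C_t)\cup\{u\}$, and $v\in Y_{t+1}$ provided that $v$ is adjacent to
$u$. Since $u$ has at least $\delta|D|$ neighbors in $D$, in both cases
$|D\cap Y_{t+1}|\ge\delta|D|/2$.
\end{subproof}

By Claim \ref{cl:end}, the walk ends within $k$ stages, and we can choose $j$ so that it
ends at the block clause of $V_j$ with probability at least $1/k$. When it does, no
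variable of $V_j$ has the value 1 and the final clause has no candidates. Then
$Y_t=\emptyset$ for all $t\ge k$.
\end{proof}

Combining Lemmas \ref{lem:amplify} and \ref{lem:walk}, we get the following bound.

\begin{thm}\label{thm:dense}
Let $H$ be a $(\Lambda,\delta)$-dense $k$-partite graph satisfying \eqref{eq:standing}.
Then
$$
R(H)\ge\frac12\,\Lambda^{\frac{w^2}{6(k+w)}},\quad\text{where}\quad
w=\left\lfloor\frac{\log\Lambda}{12\log(8/\delta)}\right\rfloor\ge1.
$$
\end{thm}

\begin{proof}
The inequality $w\ge1$ follows from \eqref{eq:standing}. Consider a regular refutation
of length $S$ and the process given by Lemma \ref{lem:walk}. We have
$(8/\delta)^{2w}\le\Lambda^{1/6}$. By Lemma \ref{lem:amplify}, the process is therefore
$(w,\sigma',\Lambda^{-1/6})$-persistent with $\sigma'=(2S)^{-1/w}$.

Let $q=\lceil k/w\rceil$. If $(\sigma')^{q-1}\ge\Lambda^{-1/6}$, then Lemma
\ref{lem:survive} gives
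$$
\Pr[Y_{qw}=\emptyset]\le k\Lambda^{-1/6}<1/k,
$$
which contradicts Lemma \ref{lem:walk}. Hence $(2S)^{q/w}>\Lambda^{1/6}$. It remains to
note that $q\le(k+w)/w$.
\end{proof}

\section{Ramsey graphs}\label{s:ramsey}

\subsection{Finding a dense compatibility graph}\label{ss:subset}

Pr\"omel and R\"odl \cite{PR99} showed that a $(c\log n)$-Ramsey graph has a large vertex
set in which the density between any two large subsets is bounded away from 0 and 1.
This fact was brought to proof complexity in \cite{LPRT17}. We need it for a wider range
of parameters and, therefore, include a proof. The argument is a standard one; cf.\
\cite{EH89,GRR00}.

\begin{lem}\label{lem:onesided}
Let $0<\lambda,\rho<1$ and $h=\lceil\log(4/\rho)\rceil$. Let $U$ be a vertex set in a
graph, and let $m=\lfloor(\lambda/2)^h|U|\rfloor\ge1$. Suppose that $d(X)\ge\rho$ for all
$X\subseteq U$ with $|X|\ge m$. Then there is $W\subseteq U$ with $|W|\ge m$ such that
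$d(A,B)\ge\rho/8$ for all disjoint $A,B\subseteq W$ of size at least $\lambda|W|$.
\end{lem}

\begin{proof}
Assume that there is no such set. We show by induction on $i$ that every $W\subseteq U$
with $|W|\ge(2/\lambda)^im$ contains a set $X$ with
$$
|X|=2^im\quad\text{and}\quad d(X)\le\rho/2+2^{-i}.
$$
For $i=h$ and $W=U$ this contradicts the hypothesis.

For $i=0$ any $m$ vertices will do. Let $i\ge1$. By our assumption, there are disjoint
$A,B\subseteq W$ of size at least $\lambda|W|$ with $d(A,B)<\rho/8$. At least half of the
vertices of $A$ have at most $\rho|B|/4$ neighbors in $B$. Among them we find a set $X_1$
by the induction hypothesis. Then at least half of the vertices of $B$ have at most
$\rho|X_1|/2$ neighbors in $X_1$. Among them we find a set $X_2$ in the same way. For
$X=X_1\cup X_2$ we get
$$
d(X)=\frac{d(X_1)+d(X_2)}4+\frac{d(X_1,X_2)}2\le\frac\rho2+2^{-i}.\qedhere
$$
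\end{proof}

We call an $n$-vertex graph $G$ \emph{$\rho$-balanced} if every set of at least $\sqrt n$
vertices has density at least $\rho$ both in $G$ and in its complement.

\begin{lem}\label{lem:balanced}
Fix $a\ge1$ and let $n$ be sufficiently large. Let $G$ be a $\rho$-balanced graph on $n$
vertices, where $\rho\ge(\log n)^{-a}$, and let $F$ have $k\le(\log n)^a$ vertices. Set
$$
h=\lceil\log(4/\rho)\rceil,\qquad\Lambda=n^{1/(32h^2)},\qquad\delta=\rho/8.
$$
Then \eqref{eq:standing} holds, and some compatibility graph of $G$ and $F$ is
$(\Lambda,\delta)$-dense.
\end{lem}

\begin{proof}
Since $h=O(\log\log n)$, the value of $\Lambda$ grows faster than any power of $\log n$.
This gives \eqref{eq:standing}.

Apply Lemma \ref{lem:onesided} to $G$ with $U=V(G)$ and $\lambda_1=n^{-1/(4h)}$. Here
$m=\lfloor2^{-h}n^{3/4}\rfloor\ge n^{2/3}$, and we obtain a set $W_1$ of at least this
size. Apply the lemma again, now to the complement of $G$, with $U=W_1$ and
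$\lambda_2=n^{-1/(16h^2)}=\Lambda^{-2}$. This time
$$
m=\bigl\lfloor2^{-h}n^{-1/(16h)}|W_1|\bigr\rfloor\ge n^{-1/(8h)}|W_1|\ge\sqrt n,
$$
and we obtain a set $W\subseteq W_1$ with $|W|\ge m$. Note that
$\lambda_2|W|\ge\lambda_1|W_1|$. Therefore, any two disjoint subsets of $W$ of size at
least $\Lambda^{-2}|W|$ have density at least $\delta$ both in $G$ and in its complement.

Choose disjoint $V_1,\ldots,V_k\subseteq W$ of size $N=\lfloor|W|/k\rfloor$. Then
$N\ge\Lambda$ and $N/\Lambda\ge\Lambda^{-2}|W|$. Between any two of these parts, the
compatibility graph agrees either with $G$ or with its complement. Hence it is
$(\Lambda,\delta)$-dense.
\end{proof}

\subsection{Logarithmic Ramsey graphs}\label{ss:log}

\begin{lem}[Erd\H{o}s, Szemer\'edi \cite{ES72}]\label{lem:ES}
For every $c>0$ there is $\rho>0$ such that, for all sufficiently large $m$, every
$(c\log m)$-Ramsey graph on $m$ vertices has at least $\rho m^2/2$ edges.
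\end{lem}

\begin{thm}\label{thm:main}
For every $c>0$ there is $\varepsilon>0$ such that the following holds for all
sufficiently large $n$. If $G$ is a $(c\log n)$-Ramsey graph on $n$ vertices and $F$ is
any graph on $k$ vertices, then
$$
R(G,F)\ge n^{\varepsilon\log^2n/(k+\log n)}.
$$
\end{thm}

\begin{proof}
Since $R(G,F)\ge n$, we may assume that $k\le\log^2n$. Any $m\ge\sqrt n$ vertices induce a
$(2c\log m)$-Ramsey graph, both in $G$ and in its complement. By Lemma \ref{lem:ES}, $G$
is $\rho$-balanced for some $\rho>0$ depending only on $c$.

Lemma \ref{lem:balanced} gives a $(\Lambda,\delta)$-dense compatibility graph, where
$\delta$ and $\log\Lambda/\log n$ are positive constants depending only on $c$. The
parameter $w$ in Theorem \ref{thm:dense} is then $\Theta(\log n)$. By that theorem and
Lemma \ref{lem:block},
$$
R(G,F)^2\ge2R(G,F)\ge n^{\Omega(\log^2n/(k+\log n))}.\qedhere
$$
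\end{proof}

Together with \eqref{eq:trivial}, this determines the regular resolution complexity of
the formulas in the question of \cite{ABRLNR21}.

\begin{cor}\label{cor:question}
If $G$ is a $(2\log n)$-Ramsey graph on $n$ vertices, then the shortest regular
refutation of $\Clique(G,\lceil2\log n\rceil)$ has length $n^{\Theta(\log n)}$.
\end{cor}

\begin{rem}
Theorem \ref{thm:main} is far from vacuous for other patterns. An $n$-vertex graph
contains at most $n^k$ of the $2^{k(k-1)/2}$ labeled graphs on $k$ vertices. Hence it is
$F$-free for almost all $F$ on $\lceil3\log n\rceil$ vertices.
\end{rem}

\subsection{Polylogarithmic Ramsey graphs}\label{ss:polylog}

The conclusion of Lemma \ref{lem:amplify} has the same form as its assumption. Applying
the lemma several times allows us to handle larger patterns.

\begin{thm}\label{thm:polylog}
Fix an integer $a\ge1$ and let $n$ be sufficiently large. If $G$ is a
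$(\log n)^a$-Ramsey graph on $n$ vertices and $F$ has $k\le(\log n)^a$ vertices, then
$$
R(G,F)\ge n^{(\log n)^{1/(13a)}}.
$$
\end{thm}

\begin{proof}
By Tur\'an's theorem, a graph with $m$ vertices and independence number at most $K$ has
average degree at least $m/K-1$. Hence $G$ is $\rho$-balanced for
$\rho=\frac12(\log n)^{-a}$. Lemma \ref{lem:balanced}, with $a+1$ in place of $a$, gives a
$(\Lambda,\delta)$-dense compatibility graph $H$ such that
$$
L:=\log\Lambda=(\log n)^{1-o(1)}\quad\text{and}\quad\log(1/\delta)=O(\log\log n).
$$

Let $r=3a$ and $\tau=L^{1/(4r)}$. Assume that $\Block(H)$ has a regular refutation of
length $S$ with $\log(2S)\le\tau L$, and consider the process given by Lemma
\ref{lem:walk}. For $1\le i\le r$, set $w_i=\lfloor L\tau^{-2i}\rfloor$. Note that
$w_i\ge\frac12L\tau^{-2i}\ge\frac12\sqrt L$.

Starting with $\sigma_0=\delta/2$ and $\theta_0=\Lambda^{-1/3}$, apply Lemma
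\ref{lem:amplify} with $w_1,\ldots,w_r$ in turn. We see that the process is
$(w_1\cdots w_i,\sigma_i,\theta_i)$-persistent, where
$$
\sigma_i=(2S)^{-1/w_i}\quad\text{and}\quad\theta_i=(4/\sigma_{i-1})^{2w_i}\theta_{i-1}.
$$
We have $\log(4/\sigma_0)\le4\tau$, and
$\log(4/\sigma_i)\le2+\tau L/w_i\le4\tau^{2i+1}$ for $i\ge1$. Therefore, for every $i\ge1$,
$$
\log(\theta_i/\theta_{i-1})\le2L\tau^{-2i}\cdot4\tau^{2i-1}=8L/\tau.
$$
It follows that $\theta_r\le\Lambda^{-1/3+8r/\tau}\le\Lambda^{-1/6}$.

The number $T=w_1\cdots w_r$ is at least $(\sqrt L/2)^{3a}\ge k$. By Lemma
\ref{lem:survive} with $q=1$, we get $\Pr[Y_T=\emptyset]\le\Lambda^{-1/6}<1/k$, contradicting
Lemma \ref{lem:walk}. Thus $\log(2R(H))>L^{1+1/(12a)}$, and the theorem follows from
Lemma \ref{lem:block}.
\end{proof}

Li \cite{Li23} constructed explicit $(\log n)^{O(1)}$-Ramsey graphs. By Theorem
\ref{thm:polylog}, regular resolution has no polynomial-length proof of any
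polylogarithmic bound on their clique number.

\subsection{Graphs with small eigenvalues}\label{ss:spectral}

Theorem \ref{thm:dense} applies also to sparser graphs, where the clique size $k$ can be
a constant.

\begin{thm}\label{thm:spectral}
For all $0<a<1$ and $b>0$ there is $\varepsilon>0$ such that the following holds for all
sufficiently large $n$ and all $k\le\log n$. Let $G$ be a regular graph on $n$ vertices
of degree $\Delta\ge n^{1-b/k}$, and let all its eigenvalues except the largest be at most
$\Delta n^{-a}$ in absolute value. Then $R(G,K_k)\ge n^{\varepsilon k}$.
\end{thm}

\begin{proof}
Since $R(G,K_k)\ge n$, we may assume that $k\ge80b/a$. The expander mixing lemma
\cite[Chapter 9]{AS16} states that
$$
e(A,B)\ge\frac\Delta n|A||B|-\Delta n^{-a}\sqrt{|A||B|}
$$
for disjoint $A$ and $B$. Hence $d(A,B)\ge\Delta/(2n)$ if $|A|,|B|\ge2n^{1-a}$. Any $k$
disjoint sets of size $\lfloor n/k\rfloor$ therefore give a $(\Lambda,\delta)$-dense
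compatibility graph, with $\Lambda=n^{a/2}$ and $\delta=n^{-b/k}/2$. These parameters satisfy
\eqref{eq:standing}. Since $\log(8/\delta)\le(4+b)(\log n)/k$, we have $w=\Omega(k)$ in
Theorem \ref{thm:dense}, and we conclude as in Theorem \ref{thm:main}.
\end{proof}

\section{Ramsey graphs with short Sherali--Adams refutations}\label{s:sa}

The Sherali--Adams system works with polynomials in the variables $x$ of a formula and
their twins $\bar x$. Its \emph{axioms} are the polynomials $x^2-x$ and $x+\bar x-1$ and,
for each clause, the product of the negations of its literals. A \emph{refutation} is an
identity
$$
P+\sum_iq_if_i=-M,
$$
where the $f_i$ are axioms, $M$ is a positive integer, $P$ and the $q_i$ are polynomials
with integer coefficients, and the coefficients of $P$ are non-negative. The
\emph{weight} of a refutation is the sum of the absolute values of all coefficients of
$P$ and of the $q_i$. Polynomial weight means polynomially many monomials with
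polynomially bounded coefficients.

We use a random geometric graph. Graphs of this kind were studied by Feige, Langberg,
and Schechtman \cite{FLS04} in connection with vector colorings and, in dimension of order
$\log^2n$, by Ma, Shen, and Xie \cite{MSX25} in connection with Ramsey numbers. Let
$r=\lceil C\log n\rceil$, where $C$ is a constant. For each $v\in\{1,\ldots,n\}$, choose a
vector $z_v\in\{-1,1\}^{r^2}$ uniformly and independently. Let $\Gamma$ be the graph in
which $u$ and $v$ are adjacent if $\langle z_u,z_v\rangle\le-r$.

\begin{lem}\label{lem:geometric}
If $C$ is a sufficiently large constant, then $\Gamma$ is $2r$-Ramsey with probability
$1-o(1)$.
\end{lem}

\begin{proof}
If $Q$ is a clique, then $0\le\|\sum_{v\in Q}z_v\|^2\le|Q|r^2-|Q|(|Q|-1)r$. Hence
$|Q|\le r+1$.

For independent sets we use two standard facts. First, there is an absolute constant
$C_1\ge1$ such that a uniformly random $r\times r^2$ sign matrix has operator norm at most
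$C_1r$, except with probability $2e^{-r^2}$ \cite[Theorem 4.4.5]{Vershynin18}. Second, if
$f$ is a convex $C_1$-Lipschitz function on Euclidean space, $y$ is a uniformly random sign
vector, and $\mu$ is a median of $f(y)$, then by Talagrand's inequality \cite{Talagrand95}
\begin{equation}\label{eq:talagrand}
\Pr\bigl[\,|f(y)-\mu|\ge t\,\bigr]\le4e^{-t^2/(16C_1^2)}.
\end{equation}

Fix $2r$ vertices, and let $X$ be the matrix whose rows are the vectors of the first $r$ of
them. Condition on $X$ and suppose that its operator norm is at most $C_1r$. Let $f(y)$ be
the Euclidean norm of the vector with entries $\max\{0,-(Xy)_i/r-1\}$, $1\le i\le r$. This
function is convex and $C_1$-Lipschitz. If $v$ is adjacent to none of the first $r$
vertices, then $f(z_v)=0$.

By the central limit theorem, $(Xy)_i\le-2r$ with probability at least $1/50$ for large
$r$. So the expectation of $f(y)^2$ is at least $r/50$. By \eqref{eq:talagrand}, the
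expectation of $(f(y)-\mu)^2$ is $O(1)$. Hence $\mu\ge\sqrt r/8$ for large $r$, and
\eqref{eq:talagrand} gives $\Pr[f(y)=0]\le4e^{-\gamma r}$, where $\gamma=1/(1024C_1^2)$.

The vectors of the last $r$ vertices are independent. Thus $\Gamma$ has an independent set
of size $2r$ with probability at most
$$
n^{2r}\bigl(2e^{-r^2}+4^re^{-\gamma r^2}\bigr).
$$
Since $n^{2r}\le e^{2r^2/C}$, this tends to 0 if $C\ge4/\gamma$.
\end{proof}

The bound on the clique number in this proof is a sum of $r^2$ squares. Each of them
depends on only one sign per vertex of the clique, and this makes it accessible to
Sherali--Adams.

\begin{thm}\label{thm:sa}
There is a constant $c$ such that, for all sufficiently large $n$, some
$(c\log n)$-Ramsey graph $G$ on $n$ vertices admits a Sherali--Adams refutation of
$\Clique(G,\lceil c\log n\rceil)$ of weight $n^{O(1)}$.
\end{thm}

\begin{proof}
Let $G$ be an outcome of $\Gamma$ that is $2r$-Ramsey, and let $c=3C$. It suffices to
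refute $\Clique(G,k)$ for $k=r+2$, since this formula is a part of
$\Clique(G,\lceil c\log n\rceil)$. Note that $2^k=n^{O(1)}$. We write $g\equiv g'$ if
$g-g'=\sum_iq_if_i$ for axioms $f_i$ and integer polynomials $q_i$ of total weight
$n^{O(1)}$.

For every $i$ and every $B\subseteq V(G)$ we have
\begin{equation}\label{eq:onehot}
\prod_{v\in B}\bar x_{i,v}\equiv1-\sum_{v\in B}x_{i,v}.
\end{equation}
This follows by induction on $|B|$. To add a vertex $u$ to $B$, multiply by
$\bar x_{i,u}$ and use the axioms $x_{i,u}+\bar x_{i,u}-1$ and $x_{i,u}x_{i,v}$, which
increases the weight by $O(n)$. For $B=V(G)$, the left-hand side of \eqref{eq:onehot} is
an axiom, and so $\sum_vx_{i,v}\equiv1$.

Fix a coordinate $\ell\le r^2$. For $s\in\{-1,1\}$, let $M_i^s$ be the product of
$\bar x_{i,v}$ over all $v$ with $z_v(\ell)\ne s$. By \eqref{eq:onehot},
$$
M_i^{+}+M_i^{-}\equiv1\quad\text{and}\quad M_i^{+}-M_i^{-}\equiv\sum_vz_v(\ell)\,x_{i,v}.
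$$
Consider the polynomial
$$
P_\ell=\sum_{s\in\{-1,1\}^k}(s_1+\cdots+s_k)^2\prod_{i=1}^kM_i^{s_i},
$$
which has non-negative coefficients and weight at most $2^kk^2$. Expanding the square, we
get
$$
P_\ell=k\prod_{t}(M_t^++M_t^-)+
\sum_{i\ne j}(M_i^+-M_i^-)(M_j^+-M_j^-)\prod_{t\ne i,j}(M_t^++M_t^-),
$$
where the sum is over ordered pairs. Replace the factors in each product one at a time.
Each replacement is multiplied by a polynomial of weight at most $2^kkn^2$, and we obtain
$$
P_\ell\equiv k+\sum_{i\ne j}\sum_{u,v}z_u(\ell)z_v(\ell)\,x_{i,u}x_{j,v}.
$$

Now sum over $\ell$ and use $\sum_{u,v}x_{i,u}x_{j,v}\equiv1$. This gives
$$
\sum_\ell P_\ell\equiv kr^2-k(k-1)r+
\sum_{i\ne j}\sum_{u,v}\bigl(\langle z_u,z_v\rangle+r\bigr)x_{i,u}x_{j,v}.
$$
The constant term equals $-kr$. If $u$ and $v$ are equal or non-adjacent, then
$x_{i,u}x_{j,v}$ is an axiom, and we drop this term. If they are adjacent, its coefficient
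is non-positive, and we move it to the left-hand side. The result is a refutation with
$M=kr$.
\end{proof}

By Theorem \ref{thm:main}, the same formulas require length $n^{\Omega(\log n)}$ in regular
resolution.

\section{Conclusion}

\que
Does Theorem \ref{thm:main} hold for general resolution? We use regularity only to ensure
that the walk in Lemma \ref{lem:walk} queries each vertex at most once. This is what
limits the walk to $k$ stages. A general refutation can forget a vertex and ask for it
again.

\que
Is $R(G,K_k)=n^{\Omega(\log n)}$ for all $(c\log n)$-Ramsey graphs and all $k$ up to a small
power of $n$? This would follow from a stronger form of Lemma \ref{lem:amplify}. Let
$\sigma$ and $\beta$ be positive constants. Is there $\varepsilon>0$ such that a
$(1,\sigma,N^{-\beta})$-persistent process with at most $N^{\varepsilon\log N}$ values is
non-empty at time $\lceil N^\varepsilon\rceil$, except with probability $N^{-\varepsilon}$?

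\que
The constant $c$ in Theorem \ref{thm:sa} is large, and the refutation certifies only one
half of the Ramsey property. Can we take $c=2$? Is there an $O(\log n)$-Ramsey graph $G$ for
which the clique formulas of both $G$ and its complement have Sherali--Adams refutations of
polynomial weight?

\que
De Rezende et al.~\cite{REGJR26} ask for lower bounds on proofs of the Ramsey property in
cutting planes and in resolution over parities. Theorem \ref{thm:sa} shows that, in a system
that can count, density between large sets need not imply hardness. The graphs of Section
\ref{s:sa} may be a useful test case for these systems.

\end{document}
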